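\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sT}{\mathcal{T}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\re}{Re}
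\DeclareMathOperator{\im}{Im}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\pair}{\langle}{\rangle}

\begin{document}

\title[Entire curves and semiorthogonal decompositions]{Entire curves of stability conditions and semiorthogonal decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the space of Bridgeland stability conditions of a smooth projective variety or orbifold, taken modulo $\C$, is complete Kobayashi hyperbolic unless the derived category has a semiorthogonal decomposition. In particular, a single non-constant entire curve of stability conditions forces such a decomposition. The same method applies to Fano manifolds with algebraic even cohomology. Any lift of the quantum central charge to stability conditions, over a sector of opening greater than $\pi$, decomposes the derived category along the eigenvalues of quantum multiplication by $c_1$. The main tools are a splitting theorem for large holomorphic discs and a lower bound for the mass of a stable object.
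\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The complex geometry of stability manifolds}
The stability conditions on a triangulated category $\sD$ form a complex manifold $\Stab(\sD)$ with a free action of $\C$ \cite{Bri07}. The first examples already show two kinds of behavior. For a Kleinian singularity, a component of $\Stab(\sD)$ covers the complement of a root arrangement \cite{Bri09}, and its quotient by $\C$ contains no entire curve. For the projective line, the quotient is the complex plane \cite{Oka06}. The first category is indecomposable, while the second has a full exceptional collection.

Lim and Rota \cite{LR} placed the Kleinian picture inside a global one, by constructing stability conditions on projective Kleinian orbisurfaces. Existence is now known for all projective varieties \cite{Li26,LLL26}, and the shape of the resulting manifolds has become the central problem. It has mostly been studied by describing them explicitly; see \cite{DV26,FLL26} for recent progress on surfaces. No such description is available for a general minimal surface, or for a general orbisurface as in \cite{LR}.

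We show that the contrast between the two examples reflects a general principle: \emph{a stability manifold can fail to be hyperbolic only if the category decomposes.} The proof requires no knowledge of the stable objects. It extracts the decomposition from the holomorphic curve itself, and for this reason it also applies to the noncommutative minimal model program of Halpern-Leistner \cite{HL23}.

\subsection*{Notation and conventions}
We work over $\C$, and $D(X)$ is the bounded derived category of coherent sheaves on $X$. We fix a surjection $v\colon K(\sD)\to\Lambda$ onto a lattice of finite rank $\varrho$. Stability conditions satisfy the support property with respect to $v$. We write $\Sigma$ for a connected component of $\Stab(\sD)$, and fix $\sigma_0\in\Sigma$. A \emph{family} is a holomorphic map to $\Sigma$. In a semiorthogonal decomposition $\sD=\pair{\sB,\sA}$ we have $\Hom(\sA,\sB)=0$. We call $\sD$ \emph{indecomposable} if one of the two terms always vanishes.

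\subsection*{Summary of results}
Throughout the paper we assume:
\begin{itemize}
\item[(F)] $\sD$ is generated by one object $G$ as a thick subcategory, and there is $N$ such that $\Hom(E,F)=0$ whenever $E,F$ are $\sigma_0$-semistable and $\phi(F)-\phi(E)>N$.
\end{itemize}
The second condition is finiteness of the global dimension of \cite{IQ23}. Assumption (F) is automatic for smooth projective varieties and orbifolds, and for the local categories of quotient singularities (Lemma \ref{lem_F}).

A tangent vector to $\Sigma/\C$ at $\sigma$ is a functional $W\in\Hom(\Lambda,\C)$, taken modulo the central charge $Z$. Its length $\abs{W}_\sigma$ is the diameter of the set of ratios $W(E)/Z(E)$, for $E$ stable. Let $\bar d$ be the distance on $\Sigma/\C$ induced by Bridgeland's metric. Our main result is the following.

\begin{thm}\label{thm_main}
If $\sD$ is indecomposable, there is a constant $C$ such that every holomorphic map $f$ from the unit disc to $\Sigma/\C$ satisfies
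\[
\abs{f'(0)}\le C\bigl(1+\bar d(f(0),\sigma_0)\bigr),
\]
and $\Sigma/\C$ is complete Kobayashi hyperbolic. In particular, if there is a non-constant holomorphic map $\C\to\Sigma/\C$, then $\sD$ has a non-trivial semiorthogonal decomposition.
\end{thm}

\begin{corollary}\label{cor_examples}
Every component of $\Stab(\sD)/\C$ is complete Kobayashi hyperbolic in the following cases:
\begin{enumerate}[(i)]
\item $\sD=D(X)$, where $X$ is a smooth projective variety whose canonical system has finite or empty base locus;
\item $\sD=D(\sS)$, where $\sS$ is the canonical stack of a projective surface $S$ with at worst Kleinian singularities, and either $K_S$ is globally generated, or $K_S$ is nef and $H^1(\mathcal O_S)\ne0$;
\item $\sD$ consists of the complexes on $[\C^n/\Gamma]$ supported at the origin, for a finite group $\Gamma\subset\mathrm{SL}_n$.
\end{enumerate}
\end{corollary}

When the central charge solves a differential equation, a sector is enough, and we can identify the whole decomposition. Write $m(E;\zeta)$ for the mass of $E$ at the parameter $\zeta$.

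\begin{thm}\label{thm_ODE}
Let $\sigma(\zeta)$ be a family over $\{\abs\zeta>R_0,\ -\alpha<\arg\zeta<\pi+\alpha\}$, with $\alpha>0$. Suppose that the functions $\zeta\mapsto Z_\zeta(E)$ span the space of solutions of an equation
\begin{equation}\label{eq_ODE}
y^{(d)}+a_1(\zeta)y^{(d-1)}+\dots+a_d(\zeta)y=0
\end{equation}
whose coefficients are holomorphic and have finite limits as $\zeta\to\infty$. Let $u_1,\dots,u_k$ be the distinct roots of $\chi(x)=x^d+\sum a_j(\infty)x^{d-j}$, and assume $\re u_1<\dots<\re u_k$. Then there is a semiorthogonal decomposition $\sD=\pair{\sD_1,\dots,\sD_k}$, with all $\sD_j\ne0$, such that
\[
\pair{\sD_1,\dots,\sD_j}=\Bigl\{E\ :\ \limsup_{r\to+\infty}\frac{\log m(E;r)}r\le\re u_j\Bigr\}.
\]
The central charges of these objects span the space of solutions of \eqref{eq_ODE} with exponential growth rate at most $\re u_j$ on the positive real axis.
\end{thm}

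The condition on real parts can always be arranged by a small rotation of $\zeta$.

\begin{corollary}\label{cor_quantum}
Let $X$ be a Fano manifold whose even cohomology is spanned by algebraic classes. Suppose that its quantum central charge lifts to a family of numerical stability conditions near $z=0$, over a sector of opening greater than $\pi$. Then $D(X)$ has a semiorthogonal decomposition with one non-zero component for each eigenvalue of $c_1(X)\star$.
\end{corollary}

Decompositions of this kind are predicted by Dubrovin's conjecture and its extensions \cite{Dub98,SS20,HL23}.

The proofs have three steps. In Section \ref{sec_discs} we show that, on a large disc of bounded speed, the central charge behaves like a finite sum of exponentials. In Section \ref{sec_mass} we deduce that every stable object satisfies
\[
\log\abs{Z(E)}\ \ge\ \re\frac{\zeta Z'(E)}{Z(E)}-\text{(a small error)}.
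\]
In Section \ref{sec_SOD} we use this to prove that the objects which are light in two opposite directions are semiorthogonal and generate $\sD$. The two theorems are deduced in Sections \ref{sec_hyp} and \ref{sec_ODE}.

\begin{remark}
The closest earlier work is that of Halpern-Leistner, Jiang and Robotis \cite{HLJR}, who attach semiorthogonal decompositions to \emph{quasi-convergent} paths. Quasi-convergence is a hypothesis on the limiting Harder--Narasimhan filtration of every object, and no such hypothesis is made here. Metrics and convexity on stability manifolds are studied from other points of view in \cite{Woo12,FKY21,FLL26}. Our rescaling arguments are adapted from Brody's lemma \cite{Bro78} and Wiman--Valiron theory \cite{Hay74}.
\end{remark}

\begin{remark}
The converse of Theorem \ref{thm_main} is false: for a wild Kronecker quiver, $\Stab/\C$ is a half-plane \cite{DK19}. We do not prove that the lift in Corollary \ref{cor_quantum} exists, or that components of rank one are generated by exceptional objects.
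\end{remark}

\section{Preliminaries}

\subsection{Masses and angles}
We use the \emph{angle} $\vartheta=\pi\phi$ in place of the phase, and write $\vartheta^\pm(E)$ for the extreme angles of $E$. The \emph{stable factors} of $E$ are the Jordan--H\"older factors of its Harder--Narasimhan (HN) factors. For $s\in\R$ put
\[
m_s(E)=\sum_A\abs{Z(A)}e^{s\vartheta(A)},
\]
summing over the stable factors. The mass $m=m_0$ is subadditive in triangles \cite[Prop.~3.3]{Ike21}. Set
\begin{gather*}
d(\sigma,\sigma')=\sup_{E\ne0}\max\Bigl\{\abs{\vartheta^\pm_\sigma(E)-\vartheta^\pm_{\sigma'}(E)},\ \Bigl|\log\frac{m_\sigma(E)}{m_{\sigma'}(E)}\Bigr|\Bigr\},\\
\norm W_\sigma=\sup_{E\text{ stable}}\frac{\abs{W(E)}}{\abs{Z(E)}}.
\end{gather*}
The metric $d$ is complete on $\Sigma$ \cite{Woo12}. Hence so is $\bar d$, the distance between $\C$-orbits. We have
\begin{equation}\label{eq_norms}
\abs{W(E)}\le\norm W_\sigma\,m_\sigma(E),\qquad\norm W_\sigma\le e^{d(\sigma,\sigma')}\norm W_{\sigma'}.
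\end{equation}
By the support property, $\norm\cdot_\sigma$ is finite, and stable objects of bounded mass have finitely many classes. Stability of a fixed object is an open condition \cite[Sec.~7]{BS15}. Along a smooth path, the functions $\vartheta^\pm(E)$ vary with speed at most $\norm{\dot Z}$, by \cite[Thm.~7.1]{Bri07}.

\begin{lemma}\label{lem_derivative}
Let $A_1,\dots,A_l$ be the stable factors of $E$ at a point $t_0$ of a smooth path, and let $z_a(t)$ be the branch of $\log Z_t(A_a)$ with $\im z_a(t_0)=\vartheta(A_a)$. Then, locally uniformly in $s$,
\[
m_s(E;t)=\sum_a\exp\bigl(\re z_a(t)+s\im z_a(t)\bigr)+O(\abs{t-t_0}^2).
\]
\end{lemma}

\begin{proof}
Near $t_0$, the HN filtration of $E$ refines the one at $t_0$, so we may assume that $E$ is semistable at $t_0$. The function $g(w)=\abs we^{s\arg w}$ is smooth and positively homogeneous of degree one. Hence $\sum g(w_a)=g(\sum w_a)(1+O(h^2))$ if the arguments of the $w_a$ lie in an interval of length $O(h)$. Apply this to the numbers $Z_t(A_a)$, and to the charges of the stable factors of $E$ at $t$. Both collections have sum $Z_t(E)$.
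\end{proof}

In particular, the derivative of $\log m(E)$ is the average of $\re(\dot Z(A)/Z(A))$ over the stable factors $A$, weighted by mass. The endpoints of a path are therefore at distance at most $\int\norm{\dot Z}$.

\begin{lemma}\label{lem_F}
Assumption \textup{(F)} holds for every $\sigma_0$ in the following cases:
\begin{enumerate}[(i)]
\item $\sD$ is the category of perfect modules over a smooth and proper dg algebra;
\item $\sD$ has a bounded t-structure whose heart has finite length and finitely many simple objects $S_a$, and $\Hom(S_a,S_b[j])=0$ for $j\gg0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $G$ be the free module, and let $E,F$ lie in the heart of $\sigma_0$. By Serre duality, $\RHom(E,G)$ and $\RHom(G,F)$ are concentrated in a range of degrees which depends only on the phases of $G$ and of its images under the Serre functor and its inverse. By smoothness, $\RHom(E,F)$ is a summand of an iterated extension of shifts of $\RHom(E,G)\otimes\RHom(G,F)$, and the shifts do not depend on $E,F$.

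(ii) Take $G=\bigoplus S_a$. The given heart has bounded phases, so the heart of $\sigma_0$ has bounded cohomological amplitude with respect to it.
\end{proof}

Case (i) includes smooth projective Deligne--Mumford stacks \cite{BLS16}.

\subsection{Subharmonic functions}
Let $K_\sigma\subset\Lambda_\C$ be the closed convex hull of the points $v(E)/Z(E)$, for $E$ stable. It is compact. If $E$ is $\sigma$-stable and has $\sigma'$-stable factors $A_a$, then
\begin{equation}\label{eq_weights}
\frac{v(E)}{Z_\sigma(E)}=\sum_aw_a\frac{v(A_a)}{Z_{\sigma'}(A_a)},\qquad w_a=\frac{Z_{\sigma'}(A_a)}{Z_\sigma(E)}.
\end{equation}
If $d(\sigma,\sigma')=\delta\le1$, then $\abs{\arg w_a}\le\delta$ and $\abs{\log\sum\abs{w_a}}\le\delta$. So $(w_a)$ is within $O(\delta)$ of a probability vector in the $\ell^1$ norm. In particular $K_\sigma$ depends continuously on $\sigma$.

\begin{lemma}\label{lem_subharmonic}
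Let $\sigma(t)$ be a family over a plane domain, and let $T_t$ be a multilinear form on $\Lambda_\C^p$ depending holomorphically on $t$. Then the functions
\[
\max_{K_{\sigma(t)}^p}\re T_t\qquad\text{and}\qquad\log\max_{K_{\sigma(t)}^p}\abs{T_t}
\]
are subharmonic (the second may be identically $-\infty$).
\end{lemma}

\begin{proof}
For $\eps>0$, let $h_\eps(t)$ be the supremum of
\[
\re T_t\Bigl(\frac{v(E_1)}{Z_t(E_1)},\dots,\frac{v(E_p)}{Z_t(E_p)}\Bigr)-\eps\sum_a\log\abs{Z_t(E_a)}
\]
over $\sigma(t)$-stable objects $E_a$. This function is continuous. Indeed, expand each argument by \eqref{eq_weights} at a nearby parameter. For some choice of factors the first term drops by at most a uniformly small amount, and the mass of each factor is at most $e^\delta$ times that of the original object.

At a given point the supremum is attained, since only finitely many classes compete. The maximizing objects stay stable nearby, so $h_\eps$ is touched from below by a harmonic function at every point. Hence it is subharmonic. The functions $h_\eps$ are locally bounded uniformly for $\eps\le1$, and converge pointwise to the first function as $\eps\to0$. That function is continuous, so it is subharmonic too.

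Applying this to $e^{g(t)+\ii\theta}T_t$ for all real $\theta$, we see that $e^{\re g}\max\abs{T_t}$ is subharmonic for every holomorphic $g$. This is equivalent to the second claim.
\end{proof}

\begin{lemma}\label{lem_systole}
For a thick subcategory $\sT\subsetneq\sD$, the function $x_\sT=\inf_{E\notin\sT}\log m(E)$ is continuous and superharmonic along every family.
\end{lemma}

\begin{proof}
It is $1$-Lipschitz for $d$. An object outside $\sT$ has a stable factor outside $\sT$, so the infimum is attained by a stable object $E$. Nearby, $x_\sT\le\log\abs{Z(E)}$, with equality at the given point.
\end{proof}

Given $W$, let $b$ be the center of the smallest rectangle with sides parallel to the axes containing $W(K_\sigma)$. It depends continuously on $(\sigma,W)$, and $\norm{W-bZ}\le\abs W$. Rescaling a path by $\exp(-\int b)$, with $W=\dot Z$, shows that its endpoints satisfy $\bar d\le\int\abs{\dot Z}$. On a disc, the rescaling can be made holomorphic:

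\begin{lemma}\label{lem_normalize}
Let $\sigma(t)$ and $W_t$ be holomorphic near a closed disc, with $\abs{W_t}\le S$ for some $S>0$. Then there is a holomorphic function $g$ with $\norm{W_t-g(t)Z_t}\le3S$ on the disc.
\end{lemma}

\begin{proof}
Let $q$ be a polynomial vanishing at the center. By Lemma \ref{lem_subharmonic} for $qW$, the boundary mean of $\re(qb)+S\abs q$ is non-negative. So $b$ has norm at most $S$ as a functional on the Hardy space $H^1_0$. By duality \cite[Ch.~IV, Sec.~1]{Gar07}, it is within $S$ of $H^\infty$ on the circle. Since $b$ is continuous, convolution with a Poisson kernel gives $g$, holomorphic near the closed disc, with $\abs{b-g}\le2S$ on the circle. Thus $\norm{W-gZ}\le3S$ on the circle, and also inside it by Lemma \ref{lem_subharmonic}.
\end{proof}

\section{A splitting theorem for large discs}\label{sec_discs}

Let $\Pi$ be either $\C$ or the universal cover of $\C^*$, with local coordinate $\zeta$. In both cases, a bounded subharmonic function on $\Pi$ is constant. A prime or $\partial$ denotes $d/d\zeta$. Given families $\sigma_n$, numbers $L_n\to\infty$ and a polynomial $P$, put
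\[
h_n^P(\zeta)=\sup_{E\ \sigma_n(\zeta)\text{-stable}}\re\frac{\bigl(P(\partial/L_n)Z_n\bigr)(E)}{Z_n(E)}.
\]

\begin{proposition}\label{prop_split}
Suppose that the domains of the $\sigma_n$ exhaust $\Pi$, and that $\norm{Z_n'}\le CL_n$. After passing to a subsequence, there are distinct $c_1,\dots,c_k\in\C$, with $1\le k\le\varrho$, such that for every polynomial $P$:
\begin{enumerate}[(i)]
\item $h_n^P\to\max_j\re P(c_j)$ in $L^1_{loc}$;
\item $h_n^P\le\max_j\re P(c_j)+o(1)$, uniformly on compact sets.
\end{enumerate}
Moreover, there are $\zeta_*\in\Pi$ and $v_{j,n}\in\Lambda_\C$ such that the value of $Z_n(v_{j,n})$ at $\zeta_*+\tau/L_n$ tends to $e^{c_j\tau}$, locally uniformly in $\tau\in\C$.
\end{proposition}

\begin{proof}
If $E$ is stable at $\zeta$, its charge at $\zeta+\tau/L_n$ has modulus at most $e^{C\abs\tau}m(E;\zeta)$. By Cauchy's estimates, on each compact set $h_n^P$ is eventually bounded by a constant depending only on $C$ and $P$. These functions are subharmonic. So, along a subsequence, they converge in $L^1_{loc}$ to a bounded subharmonic function on $\Pi$, that is, to a constant $h(P)$. Moreover $h_n^P\le h(P)+o(1)$ on compact sets \cite[Thm.~4.1.9]{Hor90}. One subsequence works for all $P$, because $h_n^P$ is uniformly Lipschitz in $P$ in each degree. It remains to compute $h(P)$.

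\emph{Step 1: choice of a point.} Let $\kappa_n=\log\max\abs{\det}$, where the maximum is over $K_{\sigma_n}^\varrho$. It is subharmonic by Lemma \ref{lem_subharmonic}, and $\varrho CL_n$-Lipschitz by \eqref{eq_weights}. So the measure $\Delta\kappa_n$ has mass $O(L_n)$ on compact sets. For fixed $R$, its mass on the disc of radius $R/L_n$ about $\zeta$ is therefore $O(R^2/L_n)$ on average over $\zeta$. Passing to a subsequence with almost everywhere convergence, we find $\zeta_*$ at which these masses tend to zero for all $R$, and at which $h_n^P(\zeta_*)\to h(P)$ for all $P$.

\emph{Step 2: a limit.} Put $\zeta=\zeta_*+\tau/L_n$. By John's theorem, we can identify $\Lambda_\R$ with $\R^\varrho$, depending on $n$, so that $\norm\cdot$ at $\tau=0$ is comparable to the standard norm with constants depending only on $\varrho$. By \eqref{eq_norms} and \eqref{eq_weights}, the charges and the sets $K_{\sigma_n}$ are then locally bounded and equicontinuous in $\tau$. Along a subsequence they converge to an entire functional $Z_\tau$ and to compact convex sets $K(\tau)\subset\C^\varrho$. These have the following properties:
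\begin{enumerate}[(a)]
\item $Z_\tau=1$ and $\abs{dZ_\tau/d\tau}\le C$ on $K(\tau)$;
\item $\max_{K(\tau)}\re W_\tau$ is subharmonic for every holomorphic $W_\tau$;
\item every extreme point of $K(\tau)$ is a complex multiple of a real vector;
\item $\kappa(\tau)=\log\max_{K(\tau)^\varrho}\abs\det$ is finite and harmonic.
\end{enumerate}
Here (c) holds because an extreme point is a limit of points $v(E)/Z_n(E)$, and (d) follows from Step 1.

\emph{Step 3: a bounded frame.} On the circle $\abs\tau=R$, choose a smooth Hermitian metric on $(\C^\varrho)^*$ which is comparable to the norm $\max_{K(\tau)}\abs W$, with constants depending only on $\varrho$. By the factorization theorem for loops \cite[Thm.~8.1.1]{PS86}, there is a holomorphic frame of $(\C^\varrho)^*$ over the disc which is orthonormal on the circle. View it as an invertible matrix $F_\tau$. On the circle, the sets $F_\tau K(\tau)$ and the function $\log\abs{\det F_\tau}+\kappa(\tau)$ are bounded in terms of $\varrho$ alone. By (b) and (d), the same bounds hold in the disc.

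Letting $R\to\infty$, Montel's theorem gives an entire invertible matrix $F_\tau$ such that $F_\tau K(\tau)$ is bounded on $\C$. The support functions of these sets are bounded and subharmonic, hence constant. Thus $K(\tau)=F_\tau^{-1}K_0$ for a fixed convex set $K_0$.

\emph{Step 4: exponentials.} Let $p$ be an extreme point of $K_0$. By (c), the holomorphic map $\tau\mapsto[F_\tau^{-1}p]$ takes values in real projective space, so it is constant. By (a), $F_\tau^{-1}p=v_p/Z_\tau(v_p)$ for a fixed real vector $v_p$. The function $Z_\tau(v_p)$ has no zeros and has bounded logarithmic derivative, so it is a multiple of $e^{c_p\tau}$ for some $c_p$. Distinct exponentials are linearly independent. Hence the $c_p$ take at most $\varrho$ values $c_1,\dots,c_k$, and
\[
h(P)=\max_{K(0)}\ \re\,P(d/d\tau)Z_\tau\big|_{\tau=0}=\max_j\re P(c_j).
\]
For the last claim, take for $v_{j,n}$ a multiple of a vector $v_p$ with $c_p=c_j$.
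\end{proof}

\section{A mass inequality for stable objects}\label{sec_mass}

Fix a sector $\Omega=\{\zeta\ne0:-\alpha<\arg\zeta<\pi+\alpha\}$, with $0<\alpha<\pi/2$. We consider families $\sigma_n$ whose domains exhaust $\Omega$, and numbers $L_n\to\infty$. We drop the index $n$. Error terms $o(\cdot)$ refer to $n\to\infty$. They are uniform in the objects, and uniform on compact subsets of $\Omega$.

\begin{definition}
The sequence is \emph{conical}, with distinct \emph{exponents} $c_1,\dots,c_k$, if
\begin{enumerate}[(C1)]
\item $d(\sigma(\zeta),\sigma_0)\le CL\abs\zeta+o(L)$ for a constant $C$;
\item $h^P\le\max_j\re P(c_j)+o(1)$ for every polynomial $P$.
\end{enumerate}
\end{definition}

Multiplying $Z$ by $e^{-\lambda L\zeta}$ preserves these conditions and replaces $c_j$ by $c_j-\lambda$. We fix a conical sequence in this section and the next.

Let $P_j$ be the Lagrange polynomials of the exponents, and put $Z_j=P_j(\partial/L)Z$. Then $Z=\sum Z_j$. Apply (C2) to $-P_j$, to $\pm\ii P_j$, and to the scalar multiples of $(x-c_j)P_j$. It follows that we can assign to each stable object $A$ a probability vector $(f_j(A))$ so that
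\begin{equation}\label{eq_fractions}
\frac{Z_j(A)}{Z(A)}=f_j(A)+o(1),\qquad\norm{L^{-1}Z_j'-c_jZ_j}=o(1).
\end{equation}
In particular,
\begin{equation}\label{eq_speed}
\frac{Z'(A)}{LZ(A)}=\sum_jf_j(A)c_j+o(1).
\end{equation}
We say that $A$ has \emph{type $j$} if $f_j(A)>1/2$. The aim of this section is Theorem \ref{thm_mass}. We first describe what happens to a stable object over one short step. Call $\tau\in\C$ \emph{non-resonant} if the numbers $\im(c_j\tau)$ are distinct modulo $2\pi$.

\begin{lemma}\label{lem_step}
Let $E$ be stable at $\zeta$, and rescale the family by a constant so that $Z_\zeta(E)=1$. Let $A$ run over the stable factors of $E$ at $\zeta+\tau/L$. Uniformly for bounded $\tau$:
\begin{enumerate}[(i)]
\item the value of $Z_j(E)$ at $\zeta+\tau/L$ is $f_j(E)e^{c_j\tau}+o(1)$;
\item $\sum_Am(A)f_j(A)=f_j(E)\abs{e^{c_j\tau}}+o(1)$.
\end{enumerate}
Uniformly for $\tau$ in a compact set of non-resonant values:
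\begin{enumerate}[(i)]\setcounter{enumi}{2}
\item $\sum_Am(A)\bigl(1-\max_jf_j(A)\bigr)=o(1)$. Hence the factors of type $j$ have total mass $f_j(E)\abs{e^{c_j\tau}}+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the coordinate $\tau$ the family has bounded speed, so $m(E)$ stays bounded. By \eqref{eq_norms} and \eqref{eq_fractions} we have $dZ_j(E)/d\tau=c_jZ_j(E)+o(1)$. This gives (i).

For (ii), put $M_j(\tau)=\sum_A\re\bigl(e^{-\ii\vartheta(A)}Z_j(A)\bigr)$. It differs from the left side of (ii) by $o(1)$, and it can be computed from the HN factors. Let $H$ be an HN factor at $\tau$. For small $h$, let $B$ run over the stable factors of $H$ at $\tau+h$. Then $\delta_B=\vartheta(B)-\vartheta(H)$ is $O(\abs h)$. With all charges evaluated at $\tau+h$, we have
\[
\sum_Be^{-\ii\vartheta(B)}Z_j(B)-e^{-\ii\vartheta(H)}Z_j(H)=\sum_Bm(B)\frac{Z_j(B)}{Z(B)}\bigl(1-e^{\ii\delta_B}\bigr).
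\]
The ratios $Z_j(B)/Z(B)$ are real up to $o(1)$. So the real part of the right side is $o(1)\abs h\,m(H)+O(\abs h^2)$. The number $e^{-\ii\vartheta(H)}Z_j(H)$ at $\tau$ is also real up to $o(1)m(H)$. Using \eqref{eq_fractions} for the variation of $Z_j(H)$ and summing over $H$, we get
\[
M_j(\tau+h)-M_j(\tau)=\re(c_jh)M_j(\tau)+o(1)\abs h+O(\abs h^2)
\]
as $h\to0$, at every $\tau$. Thus $\abs{e^{-c_j\tau}}M_j(\tau)$ has pointwise Lipschitz constant $o(1)$ everywhere, and (ii) follows.

Multiply (i) by $e^{-\ii\im(c_j\tau)}$, subtract its real part from (ii), and sum over $j$. We obtain
\[
\sum_Am(A)\sum_jf_j(A)\bigl(1-\cos(\vartheta(A)-\im(c_j\tau))\bigr)=o(1).
\]
By non-resonance, for each $A$ the last bracket is bounded below by a positive constant for all but at most one $j$. This proves (iii).
\end{proof}

For $0<\eta\le1/2$, let $x_j^\eta(\zeta)$ be the infimum of $\log m(A)$ over the objects $A$ which are stable at $\zeta$ and have $f_j(A)\ge\eta$. It is $+\infty$ if there are none.

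\begin{thm}\label{thm_mass}
For fixed $\eta$, and $\zeta,\zeta'$ in a compact subset of $\Omega$, we have
\begin{gather}
x_j^\eta(\zeta')-L\re(c_j\zeta')\le x_j^\eta(\zeta)-L\re(c_j\zeta)+o(L),\label{eq_transport}\\
x_j^\eta(\zeta)\ge L\re(c_j\zeta)-o(L).\label{eq_typemass}
\end{gather}
Moreover, every object $A$ which is stable at $\zeta$ satisfies
\begin{equation}\label{eq_mass}
\log\abs{Z(A)}\ge\re\frac{\zeta Z'(A)}{Z(A)}-o(L).
\end{equation}
\end{thm}

\begin{proof}
Let $E$ be stable with $f_j(E)\ge\eta$. By Lemma \ref{lem_step}, after a non-resonant step $\tau/L$ it has a stable factor of type $j$ and of mass at most $(1+o(1))\abs{e^{c_j\tau}}m(E)$. Fix a non-resonant $\tau_0$. Every small $u$ is the sum of the non-resonant numbers $\tau_0+u$ and $-\tau_0$. So we can travel from $\zeta$ to $\zeta'$, inside a fixed compact set, in $O(L)$ steps taken from a fixed compact non-resonant set. Replacing the object by such a factor at each step gives \eqref{eq_transport}.

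Masses at $\sigma_0$ are bounded below. By (C1), $x_j^\eta(\eps)\ge-C\eps L-o(L)$ for each fixed $\eps>0$. Take $\zeta'=\eps$ in \eqref{eq_transport} and let $\eps\to0$ to get \eqref{eq_typemass}.

Finally, let $\eta<1/k$. By \eqref{eq_speed} and \eqref{eq_typemass},
\[
\re\frac{\zeta Z'(A)}{LZ(A)}\le\max_{f_j(A)\ge\eta}\re(c_j\zeta)+O(\eta)+o(1)\le\frac{\log\abs{Z(A)}}L+O(\eta)+o(1).
\]
Since $\eta$ is arbitrary, this is \eqref{eq_mass}.
\end{proof}

The next lemma shows that \eqref{eq_typemass} is sharp for the extreme exponents. It will guarantee that our decomposition is non-trivial.

\begin{lemma}\label{lem_sharp}
Suppose that $\re c_j$ is the strict maximum or the strict minimum of the real parts of the exponents, and that $h^{P_j}\to1$ in $L^1_{loc}$. Then $x_j^{1/2}(\zeta)=L\re(c_j\zeta)+o(L)$.
\end{lemma}

\begin{proof}
Say $j=1$. Choose $u\in\Omega$ of modulus one, close to $1$ or to $-1$, such that $\gamma=\re(c_1u)$ is the strict maximum of the $\re(c_ju)$ and the $\im(c_ju)$ are distinct. Fix a small $\eps>0$. Choose $\ell\ge1/\eps$ such that $\tau=\ell u$ is non-resonant and
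\[
\abs{e^{c_j\tau}}\le\rho/8\quad(j\ne1),\qquad\text{where }\rho=\abs{e^{c_1\tau}}.
\]
By hypothesis there are points $\zeta_0=u+o(1)$ at which $\norm{Z_1}\ge1-o(1)$. Let $W$ be the value of $Z_1$ at $\zeta_0$. Put $\zeta_l=\zeta_0-l\tau/L$ for $-1\le l\le l_*=\lfloor(1-\eps)L/\ell\rfloor$, and let $N_l$ be the norm of $W$ at $\zeta_l$. We claim that, for large $n$,
\begin{equation}\label{eq_growth}
N_l\ge\tfrac12\rho N_{l-1}\qquad(0\le l\le l_*).
\end{equation}
For $l=0$ this holds because $N_{-1}\le\rho^{-1}+o(1)$, by Lemma \ref{lem_step}(i).

Assume it for $l$. Let $E$ be stable at $\zeta_l$, and let $B$ run over its stable factors at $\zeta_{l+1}$ which are not of type $1$. By Lemma \ref{lem_step}(iii), $\sum m(B)f_1(B)=o(1)m(E)$. Apply Lemma \ref{lem_step}(ii) to $E$ with step $-\tau$, and to each $B$ with step $2\tau$. This gives
\[
\sum_Bm(B;\zeta_{l-1})\le\Bigl(\sum_{j\ne1}f_j(E)\abs{e^{c_j\tau}}+o(1)\Bigr)m(E)\le\bigl(\tfrac18\rho+o(1)\bigr)m(E).
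\]
So $\sum\abs{W(B)}\le(\frac14+o(1))N_l\,m(E)$, by \eqref{eq_norms} and the inductive hypothesis. The factors of type $1$ have total mass at most $(\rho^{-1}+o(1))m(E)$ at $\zeta_{l+1}$. Taking the supremum over $E$, we find
\[
N_l\le\bigl(\tfrac14+o(1)\bigr)N_l+\bigl(\rho^{-1}+o(1)\bigr)N_{l+1},
\]
with errors independent of $l$. This proves \eqref{eq_growth}.

It follows that $\log N_{l_*}\ge L(\gamma-O(\eps))$. Since $\zeta_{l_*}=\eps u+o(1)$, the same bound holds for $\log\norm W_{\sigma_0}$, by (C1). Fix finitely many objects whose classes span $\Lambda$. One of them, say $F$, then has $\log\abs{W(F)}\ge L(\gamma-O(\eps))$. Therefore
\[
\log m(F;\zeta_0)\ge L(\gamma-O(\eps)),\qquad\log m(F;\zeta_{l_*})\le O(\eps)L.
\]
Along the segment from $\zeta_{l_*}$ to $\zeta_0$, the derivative of $\log m(F)$ is at most $L(\gamma+o(1))$, by \eqref{eq_speed}. So $\log m(F;\zeta)\le L(\re(c_1\zeta)+O(\eps))$ on the whole segment. At some point of it the derivative is at least $L(\gamma-O(\eps))$. If $\eps$ is small, \eqref{eq_speed} forces $F$ to have a stable factor of type $1$ there. Now use \eqref{eq_transport}, let $\eps\to0$, and compare with \eqref{eq_typemass}.
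\end{proof}

\section{Construction of semiorthogonal decompositions}\label{sec_SOD}

Assume that $\abs{\re c_j}\ge3\delta>0$ for all $j$. For $r_0>3$, define thick subcategories $\sB$ and $\sA$, depending on $n$:
\begin{align*}
\sB&\text{ is generated by the objects with }\log m(E;r_0)\le-\delta Lr_0;\\
\sA&\text{ is generated by the objects with }\log m(E;-r_0)\le-\delta Lr_0.
\end{align*}
Passing to stable factors, we may take the generators to be stable at $r_0$, respectively $-r_0$, with angle in $(0,\pi]$.

\begin{thm}\label{thm_SOD}
If $r_0$ is large enough, then $\sD=\pair{\sB,\sA}$ for all large $n$.
\end{thm}

We divide the proof into three lemmas. In each of them $r_0$ is fixed and $n$ is large.

\begin{lemma}\label{lem_light}
Let $1\le r\le r_0/3$. If $\log m(E;r)\le\delta Lr$, then $E\in\sB$. If $\log m(E;-r)\le\delta Lr$, then $E\in\sA$.
\end{lemma}

\begin{proof}
Fix a small $\eta$, and suppose that $\log m(E;t)\le\delta Lt$ at some $t\in[1,r_0]$. By \eqref{eq_typemass}, every stable factor $A$ at $t$ has $f_j(A)<\eta$ whenever $\re c_j>0$. By \eqref{eq_speed}, the derivative of $\log m(E)$ at $t$ is at most $-2\delta L$. So the inequality persists from $r$ to $r_0$, and
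\[
\log m(E;r_0)\le\delta Lr-2\delta L(r_0-r)\le-\delta Lr_0.
\]
The proof on the negative axis is the same.
\end{proof}

\begin{lemma}\label{lem_orth}
We have $\Hom(\sA,\sB)=0$.
\end{lemma}

\begin{proof}
We convert a bound on the mass at $\pm r_0$ into a bound on the angles at $\ii R$, for a fixed $R\gg r_0$. Let $Y$ be a stable generator of $\sB$. Put $q=1/R$. For $0<p\le1/r_0$ set $\zeta(p)=(p-\ii q)^{-1}$, and
\[
\Psi(p)=p\log m_{q/p}(Y;\zeta(p)).
\]
The path $\zeta(p)$ stays in a compact subset of $\Omega$, and $\Psi(p)\to q\,\vartheta^+(Y;\ii R)$ as $p\to0$.

By Lemma \ref{lem_derivative}, at any given $p$ the function $\Psi$ agrees to first order with $p\log\sum_ae^{y_a/p}$. Here $y_a=\re(z_a/\zeta)$, and the $z_a$ are the logarithms of the charges of the stable factors. Let $(w_a)$ be the probability vector proportional to $(e^{y_a/p})$. Since $d\zeta/dp=-\zeta^2$, we get
\[
\frac{d\Psi}{dp}=-\sum_aw_a\log w_a+\sum_aw_a\re\bigl(z_a-\zeta z_a'\bigr)\ge-o(L),
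\]
by the mass inequality \eqref{eq_mass}. The point $\zeta(1/r_0)$ is within $r_0^2/R$ of $r_0$, and the family has speed at most $(\max\abs{c_j}+1)L$. Hence
\[
q\,\vartheta^+(Y;\ii R)\le\Psi(1/r_0)+o(L)\le-\delta L+O(r_0/R)L+o(L).
\]
For large $R$ this gives $\vartheta^+(Y;\ii R)\le-\delta LR/2$.

For a stable generator $X$ of $\sA$, use $\zeta(p)=(-p-\ii q)^{-1}$ and $m_{-q/p}$. Now $y_a=-\re(z_a/\zeta)$, and the formula for $d\Psi/dp$ is unchanged. We get $\vartheta^-(X;\ii R)\ge\delta LR/2$. Thus $\Hom(X,Y[l])=0$ if $\pi l<\delta LR$.

By (C1), the angles of $X$ and $Y$ at $\sigma_0$ are at most $(C+1)Lr_0$ in absolute value. By (F), $\Hom(X,Y[l])=0$ if $\pi l>2(C+1)Lr_0+\pi N$. If $\delta R>2(C+1)r_0$ and $n$ is large, the two ranges cover $\Z$.
\end{proof}

\begin{lemma}\label{lem_generate}
If $r_0$ is large enough, $\sA$ and $\sB$ generate $\sD$ as a thick subcategory.
\end{lemma}

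\begin{proof}
Let $\sT$ be the thick subcategory which they generate, and suppose that $G\notin\sT$. The function $x=x_\sT$ of Lemma \ref{lem_systole} is superharmonic. It is at most $\log m(G)$, and at least the logarithm of the smallest mass of a non-zero object. So (C1) gives $\abs{x(\zeta)}\le(C+1)L\abs\zeta$ for $1\le\abs\zeta\le r_0$ and $0\le\arg\zeta\le\pi$. By Lemma \ref{lem_light}, $x(\pm r)\ge\delta Lr$ for $1\le r\le r_0/3$.

We follow Carleman's classical method. For $0\le s\le S=\log(r_0/3)$, put
\[
b(s)=\int_0^\pi x(e^{s+\ii\theta})\sin\theta\,d\theta.
\]
Integrating $\Delta x\le0$ by parts in $\theta$, after smoothing in the coordinate $\log\zeta$, gives
\[
b''-b+x(e^s)+x(-e^s)\le0
\]
as distributions. Hence $\beta=e^{-s}b/L$ satisfies $\abs\beta\le2(C+1)$ and $\beta''+2\beta'\le-2\delta$. Test this against $\psi(s/S)$, for a fixed bump function $\psi\ge0$ on $(0,1)$ with integral one. We obtain
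\[
2\delta S\le2(C+1)\Bigl(S^{-1}\int\abs{\psi''}+2\int\abs{\psi'}\Bigr).
\]
This is false if $r_0$ is large in terms of $C$ and $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_SOD}]
By Lemma \ref{lem_orth}, the objects $E$ which fit in a triangle $A\to E\to B$ with $A\in\sA$ and $B\in\sB$ form a triangulated subcategory, and the triangle is functorial. The category $\sD$ has a bounded t-structure, so it is idempotent complete \cite{LC07}. Therefore this subcategory is thick. It equals $\sD$ by Lemma \ref{lem_generate}.
\end{proof}

\section{Hyperbolicity}\label{sec_hyp}

It remains to find a conical sequence inside any sequence of very large discs.

\begin{proof}[Proof of Theorem \ref{thm_main}]
Discs in $\Sigma/\C$ lift to $\Sigma$. If the inequality fails, there is a sequence of families over $\{\abs t<1\}$ such that
\[
\frac{s(0)}{1+D}\to\infty,\qquad\text{where }s(t)=\abs{dZ/dt}_{\sigma(t)},\quad D=\bar d(\sigma(0),\sigma_0).
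\]
We again omit the index $n$. Choose $\eps\to0$ so slowly that $s(0)e^{-3/\eps}/(1+D)\to\infty$, and put $T=\eps^{-1/3}$.

\emph{Step 1: choice of a radius.} The function $\log s$ is subharmonic, by Lemma \ref{lem_subharmonic} for the bilinear form $dZ/dt\wedge Z$. So if\[
M(x)=\max_{\abs t=e^x}\abs t\,s(t),
\]
then $y=\log M(x)$ is convex with slope at least $1$, and $M(x)\ge s(0)e^x$. Let $x(y)$ be the inverse function, which is concave, and let $w(y)\in(0,1]$ be its left derivative. Let $y_0$ maximize the upper semicontinuous function $w(y)e^{\eps y}$ over $y\le\log M(-1)$. Write $w_0=w(y_0)$ and $x_0=x(y_0)$. Then $w(y)\le w_0e^{\eps(y_0-y)}$ on this range, and $w(y)\ge w_0$ for $y\le y_0$. Integrating these inequalities gives $x_0\ge-1-1/\eps$, as well as
\begin{gather}
\int_{-\infty}^{x(y_0-u)}M(x)\,dx\le\frac{w_0e^{y_0-(1-\eps)u}}{1-\eps}\qquad(u\ge0),\label{eq_WV1}\\
y_0-u\le\log M(x_0-w_0u)\le y_0-u+1\qquad(0\le u\le2T).\label{eq_WV2}
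\end{gather}
For \eqref{eq_WV2} we used that $(e^{\eps u}-1)/\eps\le u+1$ on $[0,2T]$ when $\eps$ is small. Put $L=w_0e^{y_0-T}$. By \eqref{eq_WV1} with $u=0$, we have $L\ge(1-\eps)s(0)e^{x_0-T}$. Thus $L/(1+D)\to\infty$.

\emph{Step 2: rescaling.} Choose $t_1$ on the circle $\log\abs t=x_0-w_0T$ at which the maximum defining $M$ is attained. Substitute $t=t_1\zeta^{w_0}$, for $\abs{\log\zeta}\le T$. These discs exhaust the universal cover of $\C^*$. By \eqref{eq_WV2}, the derivative in $\zeta$ satisfies $\abs{Z'}\le eL$ everywhere, and $\abs{Z'}\ge L$ at $\zeta=1$. By \eqref{eq_WV1} and \eqref{eq_WV2}, at $\zeta=e^{-T/2}$ we have
\[
\bar d(\sigma,\sigma_0)\le D+\frac{L\,e^{T-(1-\eps)(3T/2-1)}}{1-\eps}=o(L).
\]
Apply Lemma \ref{lem_normalize} to $W=Z'$, and multiply $Z$ by $\exp(-\int g\,d\zeta)$. With a suitable constant of integration, we get $\norm{Z'}\le3eL$, and $d(\sigma,\sigma_0)=o(L)$ at $\zeta=e^{-T/2}$. Integrating first along the circle $\abs\zeta=e^{-T/2}$ and then radially, we obtain (C1) on every compact subset of the cover.

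\emph{Step 3: conclusion.} Proposition \ref{prop_split} provides exponents $c_1,\dots,c_k$ for which (C2) holds and $h^{P_j}\to1$ in $L^1_{loc}$. We have $k\ge2$, since otherwise \eqref{eq_speed} would give $\abs{Z'}=o(L)$ at $\zeta=1$. After rotating $\zeta$, the $\re c_j$ are distinct. After multiplying $Z$ by $e^{-\lambda L\zeta}$, they are non-zero and of both signs.

By Theorem \ref{thm_SOD}, $\sD=\pair{\sB,\sA}$. Apply Lemma \ref{lem_sharp} to the exponent with the smallest real part. It gives a non-zero object with $\log m(E;1)\le0$, so $\sB\ne0$ by Lemma \ref{lem_light}. The exponent with the largest real part gives $\sA\ne0$ in the same way. This contradicts indecomposability, and proves the inequality.

The inequality says that the infinitesimal Kobayashi metric is at least $\abs\cdot/(C(1+\bar d(\cdot,\sigma_0)))$. Since $\bar d$ is bounded by the length of paths, the Kobayashi distance between $\sigma$ and $\sigma'$ is at least
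\[
\frac1C\log\Bigl(1+\frac{\bar d(\sigma,\sigma')}{1+\bar d(\sigma,\sigma_0)}\Bigr).
\]
It is therefore non-degenerate, and it is complete because $\bar d$ is.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_examples}]
Assumption (F) holds by Lemma \ref{lem_F}, so we only need indecomposability. In case (i) it is proved in \cite{KO15}.

In case (ii), the derived McKay correspondence (\cite{BKR01}, \cite[Sec.~2.2]{LR}) identifies $D(\sS)$ with $D(\tilde S)$, where $\tilde S$ is the minimal resolution. The canonical bundle of $\tilde S$ is pulled back from $S$, and $H^1(\mathcal O_{\tilde S})=H^1(\mathcal O_S)$. So either (i) applies, or $\tilde S$ is an irregular surface with nef canonical class. Such a surface has indecomposable derived category by \cite{Oka23}.

In case (iii) the Serre functor is a shift, so every semiorthogonal decomposition is orthogonal. It is then trivial, because the McKay quiver of a faithful representation is connected.
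\end{proof}

\begin{remark}
The factor $1+\bar d$ in Theorem \ref{thm_main} cannot be dropped, even for the $A_1$ singularity. Give the two simple sheaves the charges $\ii e^w$ and $\ii(1-e^w)$. By the covering theorem of \cite{Bri09}, this lifts to a family over the half-plane $\re w<0$. Its tangent vector has length at least $1$ along the real axis.
\end{remark}

\section{Differential equations and quantum cohomology}\label{sec_ODE}

\begin{proof}[Proof of Theorem \ref{thm_ODE}]
We shrink $\alpha$ and enlarge $R_0$ when necessary. We use the following compactness property of \eqref{eq_ODE}. Let $y_n$ be non-zero solutions, and let $\zeta_n\to\infty$ in a smaller sector. After scaling and passing to a subsequence, $y_n(\zeta_n+\cdot)$ converges to a non-zero solution of $\chi(\partial)y=0$. By Hurwitz's theorem:
\begin{enumerate}[(a)]
\item on discs about $\zeta_n$ with radii tending to zero, $y_n$ eventually has fewer than $d$ zeros;
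\item if $y_n$ has no zero on discs about $\zeta_n$ of a fixed radius, then $y_n'(\zeta_n)/y_n(\zeta_n)$ is bounded.
\end{enumerate}

\emph{Step 1: the speed is bounded.} Put $s=\abs{Z'}$, and suppose that $s(\zeta_n)\to\infty$ with $\zeta_n\to\infty$. As in Brody's lemma, maximize $(s(\zeta_n)^{-1/2}-\abs{\zeta-\zeta_n})s(\zeta)$. This gives points $\xi_n$ and radii $\rho_n\to0$ such that $s\le2s_n$ on $\abs{\zeta-\xi_n}\le\rho_n$, where $s_n=s(\xi_n)$ and $s_n\rho_n\to\infty$. Put $L_n=(s_n\rho_n)^{1/2}$, and substitute $\zeta=\xi_n+wL_n/s_n$ for $\abs w\le L_n$.

After normalizing by Lemma \ref{lem_normalize}, Proposition \ref{prop_split} applies with $\Pi=\C$. There are at least two exponents, since $\abs{dZ/dw}=L_n$ at $w=0$. The ratio $Z(v_{1,n})/Z(v_{2,n})$ is not affected by the normalization, and it tends to $e^{(c_1-c_2)\tau}$. So the non-zero solution $Z(v_{1,n}-v_{2,n})$ has arbitrarily many zeros in $\abs{\zeta-\xi_n}\le\rho_n$. This contradicts (a).

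Thus $s$ is bounded. An object which is stable at $\zeta$ therefore satisfies $\vartheta^+-\vartheta^-<\pi$ on a disc of fixed radius about $\zeta$, and its charge has no zero there. By (b), $\norm{Z'}$ is bounded. By Cauchy's estimates, so is the norm of each higher derivative.

\emph{Step 2: the exponents.} Step 1 and \eqref{eq_ODE} give $\norm{\chi(\partial)Z}\to0$ as $\zeta\to\infty$. Given $\zeta_n\to\infty$, apply Proposition \ref{prop_split} to $w\mapsto\sigma(\zeta_n+L_nw)$, with $L_n=\abs{\zeta_n}^{1/2}$. By part (i), applied to the scalar multiples of $\chi$, the exponents are roots of $\chi$. By part (ii) at $w=0$,
\[
\limsup_{\zeta\to\infty}\ \sup_{E\text{ stable}}\re\frac{(P(\partial)Z)(E)}{Z(E)}\le\max_j\re P(u_j)
\]
for every $P$. Hence, for \emph{every} sequence $L\to\infty$, the families $\zeta\mapsto\sigma(L\zeta)$ are conical with exponents $u_1,\dots,u_k$.

\emph{Step 3: the decomposition.} Put $\gamma^\pm(E)=\limsup_{r\to\infty}r^{-1}\log m(E;\pm r)$. For $1\le j<k$, define
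\[
\sB_j=\{E:\gamma^+(E)\le\re u_j\},\qquad\sA_j=\{E:\gamma^-(E)\le-\re u_{j+1}\}.
\]
These subcategories are thick, by subadditivity of mass. By \eqref{eq_speed}, all objects satisfy $\gamma^+\le\re u_k$.

Choose $\lambda$ with $\re u_j<\lambda<\re u_{j+1}$. By \eqref{eq_typemass} and \eqref{eq_speed}, an object $A$ which is stable at $r$ and has $\log m(A)\le\lambda r$ satisfies $\re(Z'(A)/Z(A))\le\re u_j+o(1)$ as $r\to\infty$. So there is $r_1$ with the following property: if $\log m(E;r)\le\lambda r$ for one $r\ge r_1$, then this holds for all larger $r$, and $E\in\sB_j$. The analogous statement holds for $\sA_j$ on the negative axis.

Now multiply $Z$ by $e^{-\lambda\zeta}$, and apply Theorem \ref{thm_SOD} to the families $\sigma(L\zeta)$. For large $L$, the preceding paragraph gives $\sB\subset\sB_j$ and $\sA\subset\sA_j$. Conversely, by Lemma \ref{lem_light}, any given objects of $\sB_j$ and $\sA_j$ lie in $\sB$ and $\sA$ when $L$ is large. Hence $\sD=\pair{\sB_j,\sA_j}$. The $\sB_j$ increase with $j$. So we obtain a semiorthogonal decomposition with components $\sD_j=\sB_j\cap\sA_{j-1}$, where $\sA_0=\sB_k=\sD$.

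\emph{Step 4: the components are non-zero.} Let $d_j$ be the multiplicity of $u_j$. Measure the growth of a solution together with its first $d-1$ derivatives. By Perron's theorem \cite[Ch.~X, Sec.~11]{Har02}, the solutions of growth rate at most $\re u_j$ on the positive axis form a space of dimension $d_1+\dots+d_j$. Those of growth rate at most $-\re u_{j+1}$ on the negative axis form a space of dimension $d_{j+1}+\dots+d_k$. By Step 1, the charges of objects of $\sB_j$ lie in the first space, and those of $\sA_j$ lie in the second. Together they span all solutions, so they span these two spaces. In particular $0\subsetneq\sB_1\subsetneq\dots\subsetneq\sB_k$.
\end{proof}

\subsection{Comparison with \texorpdfstring{\cite{HL23}}{the noncommutative minimal model program}}
Let $X$ be as in Corollary \ref{cor_quantum}. Let $H$ be its even cohomology, with the Poincar\'e pairing and a small quantum product $\star$. Let $\mu$ be the grading operator. In the coordinate $\zeta=1/z$, the quantum differential equation is
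\begin{equation}\label{eq_QDE}
y'=\bigl(-c_1(X)\star{}+\mu/\zeta\bigr)y.
\end{equation}
Iritani's $\hat\Gamma$-integral structure \cite{Iri09} attaches a solution $y_E$ to each $E\in D(X)$. Up to a constant and a power of $\zeta$, which are absorbed by the action of $\C$, the \emph{quantum central charge} is $Z_\zeta(E)=(y_E(\zeta),1)$.

\begin{proof}[Proof of Corollary \ref{cor_quantum}]
By the hypothesis on $H$, the $y_E$ span all solutions of \eqref{eq_QDE}. So the functions $Z_\zeta(E)$ span the solutions of a scalar equation with rational coefficients. It corresponds to the quotient of the quantum connection by the largest subconnection on which $(\cdot,1)$ vanishes.

We use the formal theory at $\zeta=\infty$ \cite[Ch.~3]{vdPS03}. The connection \eqref{eq_QDE} splits formally into blocks, whose leading terms are the generalized eigenspaces $H_u$ of $c_1(X)\star$. The quotient has slopes at most one, so the coefficients of the monic scalar equation have finite limits. The roots of $\chi$ are the numbers $-u$ whose blocks survive in the quotient. If a block did not survive, then $(\cdot,1)$ would vanish on $H_u$. But $H_u$ is an ideal, so $(a,b)=(a\star b,1)=0$ for all $a\in H_u$ and $b\in H$, which is impossible. Hence every eigenvalue occurs.

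A sector of opening greater than $\pi$ contains a closed half-plane in generic position. After rotating $\zeta$, Theorem \ref{thm_ODE} applies.
\end{proof}

The proposal of \cite{HL23} asks for two things: a lift of the quantum central charge to stability conditions, and quasi-convergence of the lift, from which the decomposition is then read off. Corollary \ref{cor_quantum} shows that, for the existence of the decomposition, a lift over a wide enough sector suffices. By the last assertion of Theorem \ref{thm_ODE}, such a lift also forces the Stokes filtration of the scalar quantum differential equation to be spanned by central charges of objects.

\end{document}
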